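\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\d}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\sC}{\mathsf C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Damping estimates and nonlinear stability of viscoelastic shear flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The stability of a viscoelastic shear flow is usually judged from the eigenvalues of an Orr--Sommerfeld problem. We justify this practice for the Oldroyd-B and upper convected Maxwell fluids with inertia, in a periodic channel in two or three dimensions. A parallel shear flow is nonlinearly exponentially stable if and only if it has no normal mode with $\re\lambda\ge0$. There is no restriction on the profile, the Reynolds number, the Weissenberg number or the viscosity ratio. The proof adapts the frequency-dependent, time-integrated damping estimates introduced by Zumbrun for relaxation shocks. Its main new ingredient is the stability of short waves whose critical layer lies at a wall. As an application, we prove that plane Couette flow is nonlinearly stable at \emph{every} shear rate, provided that the elasticity number and the ratio of polymer to solvent viscosity exceed an absolute constant.
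\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

In this paper we study the stability of shear flows of the \emph{Oldroyd-B system}
\begin{equation}\label{OB}
\begin{gathered}
\delta(\d_tu+u\cdot\nabla u)+\nabla p=\beta\Delta u+\Div\sC-U''e_1,\qquad \Div u=0,\\
\d_t\sC+\cL_u\sC=I-\sC,\qquad \cL_u\sC:=u\cdot\nabla\sC-\nabla u\,\sC-\sC\,\nabla u^T .
\end{gathered}
\end{equation}
Here $\sC$ is the symmetric conformation tensor and $(\nabla u)_{ij}=\d_ju_i$. The domain is the channel $\Omega=\mathbb T\times(0,1)\ni(x,y)$, where $\mathbb T$ is a flat torus of dimension $d-1$ and $d=2$ or $3$. The function $U(y)$ is smooth, $e_1$ is a horizontal unit vector, and $u=Ue_1$ on the walls.

The units of time and length are the relaxation time and the gap. Thus $\delta>0$ is the ratio of the Reynolds to the Weissenberg number, that is, the inverse elasticity number. The parameter $\beta\ge0$ is the ratio of solvent to polymer viscosity. The case $\beta=0$ is the \emph{upper convected Maxwell} (UCM) fluid, a hyperbolic relaxation system with a constraint. System \eqref{OB} has the steady solution
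\begin{equation}\label{shear}
\bar u=U(y)e_1,\qquad \bar\sC=I+N+N^T+2NN^T,\qquad N:=\nabla\bar u=U'e_1\otimes e_y .
\end{equation}
Linear $U$ gives plane Couette flow, and quadratic $U$ gives Poiseuille flow.

The normal modes of \eqref{shear} have been studied since Gorodtsov and Leonov \cite{GL}, mostly numerically \cite{RR,WRR,KSS}. Whether eigenvalues govern the dynamics of viscoelastic flow is a long-standing question; see \cite{R3} and the survey \cite{RT}. The stress equation has no smoothing, the nonlinearity loses derivatives, and for hyperbolic equations the spectrum need not determine even linear stability \cite{R3}.

The closest results known to us are due to Renardy. He proved linear stability of inertialess UCM Couette flow \cite{R1}. He showed that the spectrum determines the linear stability of parallel flows when $\beta>0$ \cite{R2}. He also passed from linear to nonlinear stability for a class of advective equations suited to inertialess flow \cite{R4}. Energy methods give nonlinear stability for small data \cite{GS1}, for one-dimensional perturbations \cite{GS2}, or under upper bounds on the Reynolds and Weissenberg numbers \cite{BW}. For the UCM fluid with inertia at large Weissenberg number, we know of no multi-dimensional stability theorem, linear or nonlinear.

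The obstacle is that the natural energy is not dissipated when the shear is strong. Zumbrun \cite{Z} met the same obstacle for large relaxation shocks. His idea is to give up estimates at fixed time and to work with the resolvent ODE, one frequency at a time. There one may use an exponential dichotomy on one part of the profile, and on another a symmetrizer that passes through turning points. Plancherel's theorem then gives a time-integrated damping estimate, and this is enough for a nonlinear iteration. Related damping estimates, for constant states or in one dimension, appear in \cite{FR,Sr,Ba}. We carry this idea over to \eqref{OB}.

\subsection{Main results}\label{s:results}

We first show that every flow \eqref{shear} is stable at high frequencies, with polynomial resolvent bounds in a strip that crosses the imaginary axis. {\bf See Theorem \ref{hfthm}.} The new difficulty, absent for noncharacteristic shocks, is the \emph{critical layer}, where the phase speed equals the fluid speed. A critical layer at a wall produces a boundary-layer eigenvalue problem with no small parameter. We prove that this problem is stable for all values of the parameters. {\bf See Proposition \ref{wallprop}.}

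We then prove that \emph{spectral stability of \eqref{shear} is equivalent to nonlinear exponential stability}, for all $U$, $\delta>0$ and $\beta\ge0$. {\bf See Theorem \ref{mainthm}.} Unlike \cite{Z}, we do not paralinearize. We show instead that high Sobolev norms grow at a rate independent of their order, and we interpolate.

Finally, we verify the spectral condition for plane Couette flow when $\delta+\beta$ is below an absolute constant. This condition involves only the fluid and the gap. Under it, \emph{Couette flow is nonlinearly stable at every wall speed}, hence at arbitrarily large Weissenberg and Reynolds numbers. {\bf See Theorem \ref{couettethm}.}

\section{The resolvent equation and damping of shear waves}\label{s:res}

\subsection{The resolvent equation}

Write $u=\bar u+v$ and $\sC=\bar\sC+c$. Linearize, and consider functions proportional to $e^{\lambda t+ik\cdot x}$, with $k$ in the lattice dual to $\mathbb T$. Then $\nabla=(ik,\d_y)$. Subscripts $h$ and $y$ denote horizontal and vertical components. Put $k_1=k\cdot e_1$ and
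\[
\kappa=|k|,\quad \Lambda=1+|\lambda|+\kappa,\quad s=\lambda+ik_1U,\quad S=1+s,\quad \tau=(1+\beta S)^{-1},\quad \hat Nc=Nc+cN^T .
\]
The resolvent equation is
\begin{equation}\label{res}
\begin{gathered}
\delta(s+N)v+\nabla p=\beta\Delta v+\Div c+f,\qquad \Div v=0,\qquad v(0)=v(1)=0,\\
(S-\hat N)c=-\cL_v\bar\sC+g .
\end{gathered}
\end{equation}

\begin{definition}
The flow \eqref{shear} is \emph{spectrally stable} if, for every $k$ and every $\re\lambda\ge0$, the only smooth solution of \eqref{res} with $f=g=0$ is $(v,c)=0$.
\end{definition}

In Sections \ref{s:res}--\ref{s:nl}, $U$, $\delta>0$ and $\beta_1>0$ are fixed, and all bounds are uniform in $\beta\in[0,\beta_1]$. We always have $\re S\ge\frac12$. The letter $q$ denotes a finite exponent that may change from line to line. Since $\hat N^3=0$, the last equation of \eqref{res} determines $c$ from $v$ and $g$. Hence $g$ can be absorbed in $f$ at the cost of a derivative and a power of $\Lambda$, and we take $g=0$.

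For symmetric $A$ and $\Div\xi=0$, differentiation gives
\begin{equation}\label{divL}
\Div\cL_\xi A=\xi\cdot\nabla\Div A-\d_j(A_{jl}\d_l\xi).
\end{equation}
Let $P=\d_j\bar\sC_{jl}\d_l=(\d_y+ik_1U')^2-\kappa^2-k_1^2U'^2$. The divergence of the stress equation is then
\begin{equation}\label{vp}
(S-N)\big(\delta(s+N)v+\nabla p-\beta\Delta v-f\big)=Pv+(U''c_{yy}-U'''v_y)e_1,
\end{equation}
where $Sc_{yy}=2(\d_y+ik_1U')v_y$.

The operator $\tau(P+\beta S\Delta)$ has leading term $\d_y^2$. For $k\ne0$, equation \eqref{vp} and $\Div v=0$ therefore form a first-order system for
\[
Y=(v,\ \kappa^{-1}\d_yv_h,\ \kappa^{-1}\tau Sp)\in\mathbb C^{2d},
\]
with $2d$ boundary conditions. Its coefficients are holomorphic in $\lambda$ and continuous in $\beta\ge0$. They and their $y$-derivatives are polynomially bounded in $\Lambda$. In particular, uniqueness implies existence. Moreover, for each $j$,
\begin{equation}\label{reg}
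\|Y\|_{H^j}+\|c\|_{H^j}\lesssim\Lambda^q\big(\|v\|_{H^1}+\|f\|_{H^q}\big).
\end{equation}
Indeed, $c$ is so bounded in $L^2$. The vertical momentum equation then bounds $\d_y(p-c_{yy}-\beta\d_yv_y)$. The horizontal one, tested against a bump function, bounds an average of $p$. Thus $Y$ is bounded in $L^2$, and the ODE bounds its derivatives.

For $k=0$ we have $v_y=0$ and
\begin{equation}\label{k0}
\delta\lambda v_h=(\beta+S^{-1})\d_y^2v_h+f_h .
\end{equation}
The same conclusions then hold for $(v,c)$.

\subsection{A symmetrizer away from critical layers}

\begin{lemma}\label{outer}
Given $\vartheta,\alpha_0>0$, there are $\nu_0,\Lambda_0>0$ with the following property. Let $-\nu_0\le\re\lambda\le\alpha_0$ and $\Lambda\ge\Lambda_0$. Then any solution of \eqref{res} with $g=0$ that is supported in $\{|\im S|\ge\vartheta\Lambda\}$ satisfies $\|v\|_{H^1}\lesssim\Lambda\|f\|_{L^2}$.
\end{lemma}

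\begin{proof}
The sets $\{\pm\im S\ge\vartheta\Lambda\}$ are closed and disjoint, so they can be treated separately. We take the plus sign. Introduce the Lagrangian displacement $\xi=(s-N)^{-1}v$, as in \cite{FRo}. Then $v=\lambda\xi+[\bar u,\xi]$, $\Div\xi=0$ and $(s+N)v=s^2\xi$. Since $(1+\cL_{\bar u})\bar\sC=I$, we have
\[
(1+\lambda+\cL_{\bar u})\cL_\xi\bar\sC=\cL_v\bar\sC+\cL_\xi I .
\]
Hence $c=-\cL_\xi\bar\sC-2(S-\hat N)^{-1}e$, where $e=\frac12(\nabla\xi+\nabla\xi^T)$. Pair the momentum equation with $\xi$ and use \eqref{divL}:
\begin{equation}\label{flux}
\delta\int s^2|\xi|^2+\beta\langle\nabla v,\nabla\xi\rangle-\langle P\xi,\xi\rangle-2\int\frac{|e|^2}{S}
=O\big(\|\xi\|^2+\Lambda^{-2}\|\nabla\xi\|^2+\|f\|\|\xi\|\big).
\end{equation}
Here $\langle P\xi,\xi\rangle$ is real, $2\|e\|^2=\|\nabla\xi\|^2$, and $\nabla v=s\nabla\xi+O(|\nabla\xi|+|\xi|)$. On the support, $\im S\sim|S|\sim\Lambda$. For large $\Lambda$, the real and imaginary parts of \eqref{flux} give
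\[
\Lambda^2\|\xi\|^2\lesssim\|\nabla\xi\|^2+\|f\|\|\xi\|,\qquad
\Lambda^{-1}\|\nabla\xi\|^2\lesssim(\nu_0\Lambda+1)\|\xi\|^2+\|f\|\|\xi\| .
\]
For small $\nu_0$ and large $\Lambda$, it follows that $\|\nabla\xi\|+\Lambda\|\xi\|\lesssim\|f\|$.
\end{proof}

\begin{remark}
For $\beta=0$, shear waves have turning points where $\delta(\im S)^2=\kappa^2+k_1^2U'^2$. The imaginary part of \eqref{flux} plays the role of the turning-point symmetrizers of \cite[\S5]{Z}. It requires no assumption on the number or type of these points.
\end{remark}

\section{Critical layers and high-frequency stability}\label{s:crit}

\subsection{The model problem}

Near a critical layer, on the scale $z=\kappa y$, the flow looks like inertialess Couette flow. In this subsection and the next, $\nabla=(i\hat k,\d_z)$ with $|\hat k|=1$, the shear $U'$ is constant, and $W=\hat k_1U'$. Set
\[
P=\Delta+2iW(\d_z+iW),\qquad \cM=(1-\tau)\Delta+\tau P=\d_z^2-1+2iW\tau(\d_z+iW).
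\]
Two limiting systems will arise, both with $\Div v=0$:
\begin{align}
(S-N)(\nabla p-\beta\Delta v)&=Pv, && S=1+\lambda+iWz,\quad \re\lambda\ge0,\quad \tau=(1+\beta S)^{-1};\label{modA}\\
\cM v&=\nabla p, && \tau\ \text{constant},\quad 0\le\re\tau\le1.\label{modB}
\end{align}
In both cases the scalar equation $\cM g=0$ has the following property.

\smallskip
\noindent$(*)$ \emph{The solutions bounded at $+\infty$ are the multiples of one exponentially decaying solution $g$, and $\re(\bar gg')<0$ on $\mathbb R$. The same holds at $-\infty$, with $\re(\bar gg')>0$.}
\smallskip

For constant $\tau$, the symbol of $\cM$ has negative real part at real frequencies. So there is one exponent in each open half-plane, which gives $(*)$. For nonconstant $\tau$ we have $\tau=O(1/|z|)$, which gives the decay. The function $m=\re(\bar gg')$ then satisfies
\[
m'-2W(\im\tau)m=(1-\re\tau)|g'|^2+\re\tau\,|g'+iWg|^2+(1+W^2\re\tau)|g|^2>0 .
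\]
The integrating factor grows at most polynomially, and $(*)$ follows.

\subsection{Stability of wall modes}

The explicit solutions used below go back to \cite{GL,WRR}.

\begin{proposition}\label{wallprop}
In the setting of \eqref{modA}, let $W\ne0$ and $\beta\ge0$. Let $g$ be the solution of $\cM g=0$ that decays at $+\infty$, and put $\phi(\lambda)=-g'(0)/g(0)$. Then
\[
D(\lambda):=\lambda(\phi(\lambda)-1)+iW\ne0\qquad\text{for }\re\lambda\ge0 .
\]
\end{proposition}

\begin{proof}
By conjugation we may take $W>0$. If $\beta=0$, then $\phi=iW+\sqrt{1+W^2}$, and the only zero of $D$ has negative real part. So let $\beta>0$. Put $\eps=1/\beta$ and $Z=S+\eps$, so that $\tau=\eps/Z$.

\emph{Step 1: reduction to the imaginary axis.} With $X=Z/(iW)$ we have $g=X^{-\eps}\mathsf W_{i\eps W,\,\eps-1/2}(2X)$, where $\mathsf W$ is Whittaker's function. Recall that $\mathsf W_{a,b}(\zeta)=e^{-\zeta/2}\zeta^{a}(1+O(1/\zeta))$ in closed subsectors of $|\arg\zeta|<3\pi/2$, locally uniformly in $(a,b)$ \cite{Ol}. Hence $\phi=1+\eps(1-iW)/X+O(X^{-2})$, and
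\[
D(\lambda)\to iW(1+\eps-i\eps W)\neq0\qquad\text{as }|\lambda|\to\infty,\ \re\lambda\ge0,
\]
locally uniformly in $\eps\ge0$. By $(*)$, $D$ has no poles. It is continuous in $\eps\ge0$, and $D\equiv iW$ for $\eps=0$. By the argument principle, it suffices to exclude zeros $\lambda=iWx$ with $x$ real.

Take $S=1+iWx$ and regard $g$ and $\phi=-g'/g$ as functions of $x\in\mathbb R$. By translation invariance, this $\phi$ equals $\phi(iWx)$. Since $D(0)\ne0$, we must show that $\phi\ne1-1/x$ for $x\ne0$.

\emph{Step 2: $x>0$.} Put
\[
a=\frac{\eps W}{1+\eps},\qquad G=\frac gx,\qquad \theta=G'+iaG,\qquad \rho=\frac1x+iW\tau=\frac{(1+\eps)S}{xZ}.
\]
Then $G''-G+2\rho\theta=0$, and therefore
\[
\big(|\theta|^2-(1+a^2)|G|^2\big)'=-4\re\rho\,|\theta|^2 .
\]
For $x>0$ we have $\re\rho>0$. Integrating from $+\infty$ gives $|\theta|^2>(1+a^2)|G|^2$. But $\phi=1-1/x$ means $G'=-G$, which would give equality.

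\emph{Step 3: $x=-\xi<0$.} Dots denote $\xi$-derivatives. By $(*)$, $r=1/\phi$ is finite and $\re r>0$. It solves
\[
\dot r=R(r):=1-2iW\tau r-(1+2W^2\tau)r^2,\qquad \re\tau>0,\quad \im\tau\ge0 .
\]
Suppose that $r$ equals $r_*:=\xi/(1+\xi)$ at some $\xi_1>0$. We have $\im R(r)<0$ for real $r>0$, so $r$ can cross the real axis only downward. Hence $\im r\ge0$ on $[0,\xi_1]$.

Let $Q=(Z/S)(r-r_*)$. Using $S/Z=1-\tau$ and $1-iW\tau\xi=(1+\eps)S/Z$, we find
\begin{equation}\label{Qeq}
\dot Q=\frac{2\xi(1+\eps-i\eps W)}{(1+\xi)^2}+\Big[R'(r_*)+iW\Big(\frac1S-\frac1Z\Big)\Big]Q-(1+2W^2\tau)(1-\tau)Q^2 .
\end{equation}
Since $|Z|\le(1+\eps)|S|$,
\[
\re\Big(\frac1S-\frac1Z\Big)=\frac1{|S|^2}-\frac{1+\eps}{|Z|^2}\le\frac{\eps(1+\eps)}{|Z|^2}=\re\tau .
\]
Also $\im R'(r_*)\le-2W\re\tau$. So the bracket in \eqref{Qeq} has negative imaginary part. The factors $1+2W^2\tau$ and $1-\tau$ have arguments in $[0,\frac\pi2)$ and $(-\frac\pi2,0]$, so their product has positive real part. It follows that $\re\dot Q>0$ whenever $\xi>0$ and $Q\in i[0,\infty)$.

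Now $\re Q(0)>0$ and $Q(\xi_1)=0$. At the first zero of $\re Q$ we have $Q=ib$ with $b\re(1-\tau)=\im r\ge0$. Thus $b\ge0$ and $\re\dot Q>0$ there, a contradiction.
\end{proof}

\begin{lemma}\label{liouville}
Let $(v,p)$ be a bounded solution of \eqref{modA} or \eqref{modB}, either on the line, or on a half-line with $v=0$ at the endpoint. Then $(v,p)=0$.
\end{lemma}

\begin{proof}
We have $\Div((S-N)b)=S\Div b$ for every vector field $b$. So $\Delta p=0$ in both systems. It suffices to prove that $p=0$. For then $\cM v_y=0$, so $v_y=0$ by $(*)$. In turn $\cM v_h=0$, so $v_h=0$.

On the line, $p=0$ by boundedness. On a half-line, which we may take to be $z\ge0$, we have $p=p_0e^{-z}$ and $v_y(0)=v_y'(0)=0$.

In case \eqref{modB}, and in case \eqref{modA} with $W=0$, the operator $\cM$ has constant coefficients. Moreover $\cM v_y=c_0p_0e^{-z}$ with $c_0\ne0$. Taking the Laplace transform at the exponent of $\cM$ in the right half-plane gives $p_0=0$.

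In the remaining case, $(P+\beta S\Delta)v_y=-p_0Se^{-z}$, while
\[
(P+\beta S\Delta)\big((S-1)e^{-z}\big)=-2W\big(W+i(1+\beta)\big)Se^{-z}.
\]
So $v_y=c_1(S-1)e^{-z}+c_2g$, where $c_1$ is a nonzero multiple of $p_0$. The two conditions at $z=0$ have determinant $-g(0)D(\lambda)\ne0$. Hence $p_0=0$.
\end{proof}

\subsection{The high-frequency bound}

We return to \eqref{res}. The next lemma is the form in which we use the exponential dichotomy near critical layers.

\begin{lemma}\label{inner}
There is an integer $n\ge2$ with the following property. If $g=0$, $\kappa\ge n$, $\re\lambda\ge-1/n$ and $|S(y_0)|\le\kappa/n$, then
\[
|Y(y_0)|\le\tfrac12\sup_{|y-y_0|\le n/\kappa}|Y(y)|+n\|f\|_{L^\infty}.
\]
\end{lemma}

\begin{proof}
Otherwise there is a counterexample for each $n$, which we normalize by $|Y(y_0)|=1$. In the variable $z=\kappa(y-y_0)$ we have $|Y|\le2$ for $|z|\le n$, and $f\to0$. Put $\pi=\tau Sp/\kappa$ and $W=k_1U'(y)/\kappa$. Multiplied by $\tau/\kappa^2$, equation \eqref{vp} becomes
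\[
\cM v=\Big(1-\frac NS\Big)\Big(\nabla\pi-\frac{iW\tau}{S}\pi e_y\Big)+\frac{1-\tau}{S}N\Delta v
+O\Big(\frac{|S|^2}{\kappa^2}+\frac1\kappa\Big)|Y|+O(|f|)
\]
on bounded $z$-intervals. The error terms tend to zero.

Pass to a subsequence along which $k/\kappa$, $y_0$, $\beta$ and $\tau(y_0)$ converge, and $S(y_0)$ either converges or tends to infinity. In the latter case $1/S\to0$ and $\tau$ tends to a constant, locally uniformly in $z$. We may also assume that the domains tend to a line or a half-line. By the ODE, a further subsequence of $Y$ converges locally uniformly. The limit gives a nonzero bounded solution of \eqref{modA}, with $p=(\beta+1/S)\pi$, or of \eqref{modB}, with $p=\pi$. This contradicts Lemma \ref{liouville}.
\end{proof}

\begin{theorem}[High-frequency stability]\label{hfthm}
For each $\alpha_0>0$ there are $\nu_0,\Lambda_0>0$ such that \eqref{res} is uniquely solvable for $-\nu_0\le\re\lambda\le\alpha_0$ and $\Lambda\ge\Lambda_0$. For each $j$ there is $q$ such that, in this region,
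\begin{equation}\label{hf}
\|(v,c)\|_{H^j}\lesssim\Lambda^q\|(f,g)\|_{H^q}.
\end{equation}
\end{theorem}

\begin{proof}
It suffices to prove \eqref{hf} as an a priori bound, with $g=0$. If $4(1+\|U\|_\infty)\kappa\le\Lambda$, then $|\im S|\ge\Lambda/2$ everywhere. In this case Lemma \ref{outer} and \eqref{reg} give the result.

Otherwise $\kappa\sim\Lambda$. A step of length $n/\kappa$ changes $S$ by at most $n\|U'\|_\infty$. Starting from a point where $|S|\le\kappa/2n$, we may therefore apply Lemma \ref{inner} at least $c_0\kappa$ times, for some $c_0>0$. This gives
\begin{equation}\label{loc}
|Y|\le E:=2^{-c_0\kappa}\|Y\|_{L^\infty}+2n\|f\|_{L^\infty}\qquad\text{where }|S|\le\kappa/2n .
\end{equation}

Let $\chi$ be a fixed smooth function of $\im S/\kappa$, equal to $0$ for $|\im S|\le\kappa/8n$ and to $1$ for $|\im S|\ge\kappa/4n$. Its $y$-derivatives are bounded. The field
\[
\tilde v=\chi v+i\kappa^{-2}\chi'v_y\,k
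\]
is divergence free and vanishes at the walls. By \eqref{loc}, the pair $(\tilde v,\chi p)$ solves \eqref{res} with a force of size $O(\Lambda^qE)$. Lemma \ref{outer} and \eqref{loc} give $\|v\|_{H^1}\lesssim\Lambda^qE$. By \eqref{reg},
\[
\|Y\|_{L^\infty}\lesssim\Lambda^q\big(2^{-c_0\kappa}\|Y\|_{L^\infty}+\|f\|_{H^q}\big).
\]
For large $\Lambda$ the first term is absorbed, and \eqref{hf} follows from \eqref{reg}.
\end{proof}

{\bf Conclusion:} Oldroyd-B and UCM shear flows have no short-wave instability. Only bounded frequencies can violate spectral stability in the strip.

\section{Nonlinear iteration}\label{s:nl}

Add forces $H=(f,g)$ to the momentum and stress equations of \eqref{OB}. We consider perturbations on $(-\infty,T]$ that vanish for $t\le-1$. With $D_t=\d_t+u\cdot\nabla$, define an auxiliary displacement $\zeta$, also vanishing for $t\le-1$, by
\[
D_t\zeta+\zeta=v .
\]
Put $w=(v,c,\zeta,\nabla\zeta)$. Let $\|\cdot\|_{m,\alpha}$ be the space-time $H^m$ norm on $(-\infty,T]\times\Omega$ for the measure $e^{-2\alpha t}\,dt\,dx\,dy$. Moser's product, composition and commutator inequalities hold in these norms uniformly in $T$, as one sees by summing over unit time slabs.

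\subsection{Growth of high norms}

\begin{proposition}\label{tame}
There is $\alpha_0>0$, \emph{independent of $m$}, with the following property. For each $m\ge4$ there are $\eta_m,C_m>0$ such that every smooth solution with $\eta:=\|w\|_{W^{1,\infty}}+\|H\|_{L^\infty}\le\eta_m$ satisfies
\[
\|w\|_{m,\alpha_0}\le C_m\|H\|_{m,\alpha_0}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: symmetric form.} The following variables are an Eulerian variant of those of Boyaval \cite{Bo}. Let
\[
G=I-\nabla\zeta,\quad J=\det G,\quad A=G\sC G^T,\quad \Theta=J^{-1}\sC G^T,\quad K=JG^{-1}=J^2\Theta A^{-1}.
\]
Put $a=(A-\bar\sC,\,J-1)$ and $\theta=\Theta-\bar\sC$. Differentiating the equation for $\zeta$ gives
\begin{equation}\label{Geq}
D_tG=-G\nabla u+N+\nabla\zeta .
\end{equation}
We have $\sC=\Theta K^T$, and $\d_jK_{jl}=0$ by Piola's identity. Using also $\Div u=0$, we obtain
\begin{equation}\label{sym}
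\begin{gathered}
\delta D_tv_i+\d_ip=\beta\Delta v_i+K_{jl}\d_j\theta_{il}+\Phi,\\
D_t\theta=\nabla v\,\Theta+\Phi,\qquad D_t(a,\zeta)=\Phi .
\end{gathered}
\end{equation}
Each $\Phi$ is a smooth function of $(y,w,H)$ that vanishes for $(w,H)=0$. Note that $w$ is a smooth function of $(y,v,\theta,a,\zeta)$.

Below, $\|\cdot\|=\|\cdot\|_{0,\alpha}$ with $\alpha$ large. The constants $C$, and those in $O(\cdot)$, are independent of $m$ and $\alpha$. The letter $Z$ denotes a product of $|Z|$ derivatives in $(t,x)$. We write $X\equiv X'$ if
\[
\|X-X'\|\le C_m\mathcal R,\qquad \mathcal R:=\eta\big(\|w\|_{m,\alpha}+\beta\|\nabla v\|_{m,\alpha}\big)+\|H\|_{m,\alpha}.
\]
We claim that, for $0\le i\le m$,
\begin{equation}\label{ind}
\d_y^iZw\equiv0,\quad \beta\d_y^iZ\nabla v\equiv0\quad(i+|Z|\le m),\qquad \d_y^iZ\nabla_xp\equiv0\quad(i+|Z|<m).
\end{equation}
For small $\eta_m$ this proves the proposition.

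\emph{Step 2: $i=0$.} Apply $Z$ to \eqref{sym}. It commutes with the coefficients of the base flow, so all commutators are $\equiv0$. Also $Z\Phi\equiv O(|Z(v,\theta,a,\zeta)|)$. Use the energy density
\[
\delta|Zv|^2+J^2(Z\theta\,A^{-1}):Z\theta+|Z(a,\zeta)|^2 .
\]
The pressure drops out. The first-order coupling terms add up to $2\d_j(K_{jl}Zv_i\,Z\theta_{il})$, which integrates to zero. For $\alpha\ge C$ we get $Zw\equiv0$ and $\sqrt\beta\,Z\nabla v\equiv0$.

For $|Z|<m$, the momentum equation now bounds $\nabla(Z\nabla_xp)$ by $C_m\mathcal R$ in the weighted space $L^2_tH^{-1}(\Omega)$. Ne\v cas' inequality, $\|\pi\|_{L^2}\lesssim\|\nabla\pi\|_{H^{-1}}$ for $\pi$ of mean zero, gives $Z\nabla_xp\equiv0$.

\emph{Step 3: induction on $i$.} Let $\Gamma=\d_y^iZ$ with $i\ge1$ and $i+|Z|\le m$. Since $w$ contains $\d_y\zeta$, the inductive hypothesis shows that $\Gamma\zeta$, $\Gamma\d_t\zeta$ and $\Gamma\nabla_x\zeta$ are $\equiv0$. Since $Gv=(\d_t+U\d_1+1)\zeta$, also $\Gamma v\equiv0$.

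Put $z=\Gamma\d_y\zeta_h$. Up to quadratic terms,
\[
\Div\zeta=1-J,\qquad c=(A-\bar\sC)+\nabla\zeta\,\bar\sC+\bar\sC\,\nabla\zeta^T .
\]
Hence $\Gamma\d_y\zeta_y\equiv O(|\Gamma a|)$ and $\Gamma w\equiv O(|z|+|\Gamma a|)$. Because $\bar\sC_{yy}=1$, also $\Gamma c_{hy}\equiv z+O(|\Gamma a|)$.

Applying $\d_y^{i-1}Z$ to the horizontal momentum equation gives
\begin{equation}\label{hm}
\beta\Gamma\d_yv_h+\Gamma c_{hy}\equiv0 .
\end{equation}
Equation \eqref{Geq} gives $\beta D_tz\equiv\beta\Gamma\d_yv_h+O(\beta|\Gamma w|)$. Therefore
\[
\beta D_tz+z\equiv O(\beta|z|+|\Gamma a|),\qquad D_t\Gamma a\equiv O(|z|+|\Gamma a|).
\]
The $L^2$ estimates for these transport equations read
\begin{align*}
(\beta\alpha+1)\|z\|&\le C\beta\|z\|+C\|\Gamma a\|+C_m\mathcal R,\\
\alpha\|\Gamma a\|&\le C\|z\|+C\|\Gamma a\|+C_m\mathcal R .
\end{align*}
For $\alpha=\alpha_0$ large, independently of $m$, we conclude that $\Gamma w\equiv0$.

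Next, $\beta\Gamma\nabla_xv\equiv0$ by induction. With \eqref{hm} and $\Div v=0$, this gives $\beta\Gamma\nabla v\equiv0$. Finally, applying $\d_y^{i-1}Z\nabla_x$ to the vertical momentum equation gives the last assertion of \eqref{ind}.
\end{proof}

\begin{remark}\label{uniq}
The energy estimate of Step 2, with no derivatives, applies also to the difference of two solutions and to the linearized system. It gives uniqueness of $C^2$ solutions. It also shows that a solution of the homogeneous linearized system on $(-\infty,T]$ with $\|w\|_{2,\alpha_0}<\infty$ is zero. In particular, there are no modes with $\re\lambda>\alpha_0$.
\end{remark}

\subsection{The time-integrated damping estimate}

\begin{proposition}\label{damp}
Suppose that \eqref{shear} is spectrally stable for $\beta=\beta_*\in[0,\beta_1)$. Then there is $\nu>0$ such that the following holds uniformly for $\beta\ge0$ near $\beta_*$. Let $(v,c,\zeta)$ be smooth, vanish for $t\le-1$, and solve the linearized equations on $(-\infty,T]$ with source $F$. Then for each $j\ge4$, with $q=q(j)$ and a constant independent of $T$,
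\begin{equation}\label{idamp}
\|w\|_{j,-\nu}\lesssim\|F\|_{j+q,-\nu}.
\end{equation}
\end{proposition}

\begin{proof}
The set $\Lambda\le\Lambda_0$ involves finitely many $k$ and a compact set of $\lambda$. By continuity of the ODE in $(\lambda,\beta)$, the bound \eqref{hf} extends to a whole strip $-\nu\le\re\lambda\le\alpha_0$. The solution is holomorphic in $\lambda$ there. The equation for $\zeta$ is solved by dividing by $S$.

Extend $F$ beyond $T$ with compact support and comparable norm. Take its Laplace transform, solve \eqref{res}, and invert on the line $\re\lambda=-\nu$. By Plancherel's theorem, the result satisfies \eqref{idamp}. Moving the contour to $\re\lambda=\alpha_0$ shows that its norm $\|\cdot\|_{j,\alpha_0}$ is finite. By Remark \ref{uniq}, it equals $w$ for $t\le T$.
\end{proof}

\subsection{Nonlinear stability}

Given data $(v_0,c_0)\in H^\ell(\Omega)$ with $\Div v_0=0$, the equations and the Leray projection determine formal time derivatives $(v_i,c_i)\in H^{\ell-2i}$ at $t=0$. We call the data \emph{compatible} if $v_i$ vanishes on the walls for $2i\le\ell-2$.

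\begin{theorem}\label{mainthm}
Let $U$ be smooth, $\delta>0$, $\beta\ge0$ and $d\in\{2,3\}$. The following are equivalent.
\begin{enumerate}
\item[(i)] The flow \eqref{shear} is spectrally stable.
\item[(ii)] There is $\nu>0$ such that for every $j$ there are $\ell$, $\eps_0$ and $C$ with the following property. Compatible data with $\eps:=\|(v_0,c_0)\|_{H^\ell}\le\eps_0$ generate a unique global $C^2$ solution of \eqref{OB}, and
\[
\|(u-\bar u,\ \sC-\bar\sC)(t)\|_{H^j(\Omega)}\le C\eps e^{-\nu t}\qquad\text{for }t\ge0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Denote the given value of $\beta$ by $\beta_*$, and take $\beta_1=\beta_*+1$. Assume (i). Fix $j\ge4$, and take $\nu$ and $q$ from Proposition \ref{damp}. Choose $m$ so large that $\vartheta=(q+1)/(m-j)$ satisfies
\begin{equation}\label{choice}
\vartheta\alpha_0\le(1-\vartheta)\nu .
\end{equation}
This is possible because $\alpha_0$ does not depend on $m$.

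\emph{Step 1: the forced problem.} Let $\beta>0$ be near $\beta_*$. Let $H$ be smooth and supported in $-1\le t\le0$, with $\|H\|_{H^m}\le\eps$. We use the standard local theory for $\beta>0$: there is a smooth solution vanishing for $t\le-1$, and it continues as long as its $H^4(\Omega)$ norm stays bounded. This follows from the Stokes--transport iteration of \cite{GS1}. The base flow contributes only a drift tangent to the walls and linear terms with smooth coefficients.

Let $\mathcal A(T)=\|w\|_{j,-\nu}$, and let $\cN_i(t)$ be the $H^i$ norm of $w$ on $[t-1,t]\times\Omega$. By Sobolev embedding, Proposition \ref{tame} applies while $\mathcal A$ is small. For $-1\le t\le T$ we then have
\[
\cN_j(t)\lesssim\mathcal Ae^{-\nu t},\qquad \cN_m(t)\lesssim\eps e^{\alpha_0t}.
\]
Interpolation and \eqref{choice} give $\cN_{j+q+1}(t)\lesssim\mathcal A^{1-\vartheta}\eps^\vartheta$.

The nonlinear terms are $\delta v\cdot\nabla v$, $\cL_vc$ and $v\cdot\nabla\zeta$. On each slab their $H^{j+q}$ norm is $\lesssim\cN_j\cN_{j+q+1}$. Hence \eqref{idamp} yields
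\[
\mathcal A\le C\eps+C\mathcal A^{2-\vartheta}\eps^\vartheta .
\]
By continuity in $T$, $\mathcal A\le2C\eps$ for small $\eps$. The bound on $\cN_m$ then shows that the solution is global.

All these bounds are uniform in $\beta$. By approximation and compactness, they give a global solution with the same bounds for $\beta=\beta_*$, even if $\beta_*=0$, and for any small $H\in H^m$ supported in $-1\le t\le0$.

\emph{Step 2: initial data.} Take $\ell=3m+6$. For $t\le0$, form the Taylor polynomial $\sum_{i\le m+1}t^i(v_i,c_i)/i!$. Multiply it by a smooth cutoff that vanishes for $t\le-1$ and equals $1$ near $t=0$. The result solves the forced equations for $t\le0$, with a force $H$ whose first $m$ time derivatives vanish at $t=0$, as does $H$ itself. Extended by zero, this force satisfies $\|H\|_{H^m}\lesssim\eps$.

Step 1 gives a global solution with this force. By uniqueness it takes the prescribed data at $t=0$. The bound on $\cN_j$ gives decay in $H^{j-1}(\Omega)$. Since $j$ is arbitrary, (ii) follows.

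\emph{Step 3: the converse.} Assume (ii), and consider a mode with $\re\lambda\ge0$. Cut off its real part so that it vanishes for $t\le-1$ and is unchanged for $t\ge-\frac12$. Let $H$ be the residual of this function in the linearized equations.

For any $T$ and small $\eps$, Proposition \ref{tame} and the approximation in Step 1 give a solution $w_\eps$ on $(-\infty,T]$ with force $\eps H$. It is $O(\eps)$ in any prescribed Sobolev norm, and its value at $t=0$ is compatible. By compactness and Remark \ref{uniq}, $(v_\eps,c_\eps)/\eps$ converges to the real part of the mode on $[0,T]$. So this real part obeys the decay bound in (ii). The same holds for the imaginary part, and the mode is zero.
\end{proof}

\section{Application: plane Couette flow at every shear rate}\label{s:couette}

\subsection{The inertialess UCM problem}

For $\kappa>0$, the next lemma is the known stability of the Gorodtsov--Leonov modes \cite{GL,R1}. We also need the limit $\kappa=0$, which corresponds to infinite Weissenberg number, so we include a short proof.

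\begin{lemma}\label{GLlem}
Let $\kappa\ge0$, $a\in\mathbb R$, $B=\sqrt{\kappa^2+a^2}$ and $S=1+\lambda+iay$, with $\re\lambda\ge0$. Suppose that $h''=\kappa^2h$ and that $\big((\d_y+ia)^2-B^2\big)\psi=Sh$ for some $\psi\in H_0^2(0,1)$. Then $h=0$.
\end{lemma}

\begin{proof}
We have $\int Sh\,e^{iay}g\,dy=0$ whenever $g''=B^2g$. The determinant of these two conditions on $h$ is a nonzero multiple of
\[
\iint S(y_1)S(y_2)e^{ia(y_1+y_2)}\omega(y_1-y_2)\,dy_1\,dy_2,\qquad \omega(t)=\frac{\sinh\kappa t}{\kappa}\,\frac{\sinh Bt}{B}.
\]
This is nonzero if $a=0$. Otherwise reflect, translate and rescale so that $a=1$ and the interval is $[-L/2,L/2]$. This does not change $\re\lambda$. Integration in $y_1+y_2$ leaves a positive multiple of
\[
I_1\lambda^2+I_2\big(\lambda+\tfrac12\big)+\tfrac L4I_3 .
\]
Here, with convolutions on the half-line evaluated at $L$,
\[
I_1=\omega*\sin t,\qquad I_2=\omega*(t\sin t)',\qquad I_3=(t\omega)*\sin t-\omega*(t\sin t).
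\]
A quadratic with positive coefficients has no root with $\re\lambda\ge0$. So it suffices to show that each $I_j$ is positive.

Take Laplace transforms in $L$, with dual variable $z$. Put $X=z^{-2}$ and $\mu=B+\kappa$, so that $B-\kappa=1/\mu$. Then
\begin{gather*}
\hat\omega=\frac{2z^{-3}}{(1-\mu^2X)(1-\mu^{-2}X)}=2z^{-3}\sum_{n\ge0}\frac{(4\kappa^2X)^n}{(1-X)^{2n+2}},\\
\hat I_1=\frac{X\hat\omega}{1+X},\qquad \hat I_2=\frac{2X\hat\omega}{(1+X)^2},\qquad
\hat I_3=\frac{\hat I_1}{z}\Big(\frac2{1-\mu^2X}+\frac2{1-\mu^{-2}X}-1-\frac2{1+X}\Big).
\end{gather*}
Since $(1-X)(1+X)=1-X^2$ and $\mu^{2n}+\mu^{-2n}\ge2$, these are nonzero power series in $1/z$ with nonnegative coefficients. So the $I_j$ are nonzero power series in $L$ with nonnegative coefficients.
\end{proof}

\subsection{Inertia and solvent viscosity}

\begin{theorem}\label{couettethm}
There is an absolute constant $\eps_*>0$ with the following property. Let $\delta>0$ and $\beta\ge0$ satisfy $\delta+\beta\le\eps_*$. Then plane Couette flow $U=\gamma y$ is spectrally stable for every $\gamma\in\mathbb R$, every torus $\mathbb T$, and $d=2,3$. Hence it is nonlinearly exponentially stable in the sense of Theorem \ref{mainthm}(ii).
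\end{theorem}

\begin{proof}
Assume $\delta+3\beta\le\frac12$, and consider a nonzero mode with $\alpha=\re\lambda\ge0$. Put $a=k_1\gamma$ and $B=\sqrt{\kappa^2+a^2}$. Implicit constants in this proof are absolute. The symbol of $-P$ is $(\eta+a)^2+B^2$, so
\begin{equation}\label{Pc}
-\langle P\varphi,\varphi\rangle\ge\max\big\{\tfrac12\|\nabla\varphi\|^2,\ (1+B^2)\|\varphi\|^2\big\}\qquad\text{for }\varphi\in H_0^1(0,1).
\end{equation}
Let $\psi=v_y$ and $\sigma=\d_yp+\delta s\psi$. The divergence of \eqref{vp} gives $\Delta p=-2i\delta a\psi$. Together with the vertical component of \eqref{vp}, this yields
\begin{equation}\label{OS}
(P+\beta S\Delta)\psi=S\sigma,\qquad \Delta\sigma=\delta s\Delta\psi,\qquad \psi\in H_0^2(0,1).
\end{equation}

\emph{Step 1: $\psi\ne0$.} If $\psi=0$, then $\nabla p=0$ and $(P+\beta S\Delta)v=\delta Ssv$. Pair this equation with $v$. The imaginary part is
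\[
\int\im S\,\big(\beta|\nabla v|^2+\delta(1+2\alpha)|v|^2\big)=0 .
\]
So $\im S$ vanishes somewhere, and $|\im S|\le|a|$ on $[0,1]$. The real part then gives $-\langle Pv,v\rangle\le\beta|a|\|v'\|\|v\|+\delta a^2\|v\|^2$. By \eqref{Pc}, $v=0$, a contradiction.

\emph{Step 2: $|S|\le4+|a|$.} We argue as in Howard's semicircle theorem. The bound is clear if $s$ has a zero in $[0,1]$. Otherwise put $\chi=\psi/s$. Since $P(s\chi)=SP\chi-\Delta\chi$, pairing the second equation of \eqref{OS} with $\chi$ gives
\[
Q+\int(\beta s-S^{-1})|\Delta\chi|^2+2ia\beta\langle\chi',\Delta\chi\rangle+\delta\int s^2|\nabla\chi|^2=0,
\qquad Q:=\langle P\chi,\Delta\chi\rangle .
\]
The first and third terms are real. By \eqref{Pc}, $Q\ge\max\{\frac12\|\Delta\chi\|^2,\ B^2\|\nabla\chi\|^2\}$. The imaginary part of the identity is
\[
\int\im S\,\big((\beta+|S|^{-2})|\Delta\chi|^2+2\delta\alpha|\nabla\chi|^2\big)=0,
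\]
so $|\im S|\le|a|$. The real part then gives $\big(1-\frac2{1+\alpha}-3\beta-\delta\big)Q\le0$. Hence $\alpha\le3$.

\emph{Step 3: $\sigma$ is almost harmonic.} Write $\sigma=h+\sigma_0$, with $\Delta h=0$ and $\sigma_0\in H_0^1$. Let $\|\sigma\|_*=\|\nabla\sigma\|+\|\sigma\|$. Pair the two equations \eqref{OS} with $\Delta\psi$ and $\sigma_0$, respectively. Step 2 and \eqref{Pc} give
\[
(1+B^2)\|\nabla\psi\|\le\|\nabla(S\sigma)\|\lesssim(1+B)\|\sigma\|_*,\qquad
\|\sigma_0\|_*\lesssim\delta(1+B)\|\nabla\psi\|\lesssim\delta\|\sigma\|_* .
\]
For small $\delta$ it follows that $h\ne0$ and $\|\sigma_0\|_*\lesssim\delta\|h\|_*$. After a reflection, normalize so that $h(0)=1\ge|h(1)|$. Then $|h|\le1$ and $\|h\|_*^2\lesssim1+\kappa$. Since $(1+\kappa)\|\sigma_0\|_{L^\infty}^2\lesssim\|\sigma_0\|_*^2$, we obtain
\begin{equation}\label{sig}
\|\sigma-h\|_{L^\infty}\lesssim\delta,\qquad |h(y)-e^{-\kappa y}|\le2y .
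\end{equation}

\emph{Step 4: compactness.} Suppose that there is a sequence of such modes with $\delta+\beta\to0$. We pass to subsequences freely. If $B$ stays bounded, then so do $\lambda$ and $\|\psi\|_{H^2}$, and the limit contradicts Lemma \ref{GLlem}. So $B\to\infty$.

The first equation of \eqref{OS} reads $\cM\psi=\tau S\sigma$, where $\cM=(1-\tau)\Delta+\tau P$. Introduce the local scale $b=(\kappa^2+a^2|\tau|)^{1/2}$ and the variable $z=\int_0^yb\,dy$. By Step 2, $\min b\to\infty$. Also
\begin{equation}\label{slow}
|\d_z\log\tau|+|\d_z\log b|\lesssim\beta,\qquad |\d_zS|\le|\tau|^{-1/2}\le1+\sqrt\beta\,|S| .
\end{equation}

We have $\re((1-\tau)\bar\tau)\ge0$. So at a real frequency $\eta$, the frozen symbol of $\cM$ has modulus $\gtrsim\eta^2+b^2$, and it has negative real part. In the variable $z$, the transposed equation $\cM^Tg=0$ is therefore an $O(\beta)$ perturbation of a $2\times2$ system with the following properties. Its matrix is bounded and has derivative $O(\beta)$. It has one eigenvalue on each side of the imaginary axis, uniformly away from that axis. Such a system has an exponential dichotomy, uniformly for small $\beta$ \cite[Lectures 4 and 6]{Co}. Hence $\cM^Tg=0$ has a solution with $|(g,\d_zg)|=1$ at $z=0$ and $|g|\lesssim e^{-c_0z}$. Since $\psi\in H_0^2$,
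\begin{equation}\label{orth}
\int\frac{\tau S}{b}\,\sigma g\,dz=0 .
\end{equation}

Divide \eqref{orth} by the value of $\tau S/b$ at $0$ and pass to the limit. Dominated convergence applies by \eqref{sig} and \eqref{slow}. Let $(\hat\kappa,\hat a)=\lim(\kappa/b(0),\,a/B)$. Then $\sigma\to e^{-\hat\kappa z}$, and $g$ tends to a nonzero multiple of $e^{-\mu z}$ with $\re\mu>0$.

If $|S(0)|\to\infty$, then $S/S(0)\to1$ by \eqref{slow}. We get $\int_0^\infty e^{-(\mu+\hat\kappa)z}dz=0$, which is absurd.

If $S(0)\to S_0$, then $\tau\to1$, $S\to S_0+i\hat az$ and $\mu=1-i\hat a$. We get $S_0=-i\hat a/(1+\hat\kappa-i\hat a)$. Thus $\re S_0\le\frac12$, contradicting $\re S_0\ge1$.
\end{proof}

\section{Discussion and open problems}\label{s:disc}

Theorems \ref{hfthm} and \ref{mainthm} reduce the nonlinear stability of any flow \eqref{shear} to finitely many Orr--Sommerfeld problems on a compact set of $\lambda$. For Poiseuille flow, computations find both stable and unstable parameter ranges \cite{KSS}. We have not verified the spectral condition in that case, and it is a natural target for computer-assisted proof.

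For Couette flow, we need $\delta$ and $\beta$ to be small, though independently of the shear rate. Computations indicate stability in a much larger range \cite{RR,WRR}. Proposition \ref{wallprop} settles the one-wall problem for all $\beta$, but the interaction of two walls for general $\beta$ remains open.

Our iteration loses derivatives, and we have not estimated the size of the basin of attraction. Theorem \ref{couettethm} is thus consistent with a finite-amplitude transition at large Weissenberg number. A paralinearized version of Lemmas \ref{outer} and \ref{inner}, in the manner of \cite{Z}, might remove the loss.

\end{document}
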